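\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.35cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathsf M}\newcommand{\MI}{\mathsf M_{\mathrm I}}
\newcommand{\V}{\mathsf V}\newcommand{\K}{\mathsf K}\newcommand{\G}{\mathsf G}
\newcommand{\B}{\mathsf B}\renewcommand{\P}{\mathsf P}
\newcommand{\cC}{\mathcal C}\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}
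\newcommand{\PS}{\mathcal V_{\mathrm P}}
\newcommand{\ft}{\mathfrak t}\newcommand{\f}{\mathfrak f}\newcommand{\z}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\renewcommand{\d}{\mathrm d}\newcommand{\ii}{\mathrm i}\newcommand{\q}{\mathrm q}
\newcommand{\Gc}{\Gamma_{\mathrm c}}
\DeclareMathOperator{\ran}{ran}\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\supp}{supp}

\begin{document}
\begin{center}
{\Large\bf The Unruh State for Maxwell Theory and Linearized Gravity\\[2mm]
on Kerr Black Holes:\\[3mm] Flux Decomposition and Hadamard Property}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct the Unruh state for the Maxwell potential and for the linearized Einstein equations on every subextremal Kerr black hole. It is defined on the whole algebra of compactly supported gauge-invariant observables, and it is Hadamard in the exterior, across the event horizon and up to the inner horizon. For a Schwarzschild black hole we also obtain the Hartle--Hawking state on the same region. The construction rests on a gauge-invariant splitting of the commutator into a flux through the past horizon and a flux from infinity, each of which is positive at positive frequencies. From the theory of black hole stability we use only decay at bounded radius, in an arbitrary gauge.
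\end{abstract}

\paragraph*{Keywords:} Unruh state, Hadamard states, linearized gravity, Maxwell theory, Kerr spacetime, Hawking radiation.
\paragraph*{MSC 2020:} Primary: 81T20, 83C57; Secondary: 35Q61, 58J47, 83C45.

\tableofcontents

\section{Introduction}

In algebraic quantum field theory, a free gauge theory on a globally hyperbolic spacetime is given by a field operator $\P$ and a gauge operator $\K$ with $\P\K=0$. Its gauge-invariant observables are labelled by conserved test sections, and their commutator comes from the causal propagator $\G_1$ of $\square_1=\P+\K\K^*$:
\[
\cC=\ker(\K^*|_{\Gc}),\qquad \PS=\cC/\ran(\P|_{\Gc}),\qquad \q(f,f')=\ii(f,\G_1f').
\]
A quasifree state on the algebra $\mathrm{CCR}(\PS,\q)$ is specified by its covariances, two non-negative Hermitian forms $\Lambda^\pm$ on $\PS$ with $\Lambda^+-\Lambda^-=\q$. As in \cite{GW} and \cite[Section~6.2]{MS}, the state is called \emph{Hadamard} if $\Lambda^\pm(f,f')=(f,\lambda^\pm f')$ on $\cC$, for continuous operators $\lambda^\pm\colon\Gc\to\Gamma$ such that
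\begin{itemize}
\item[(i)] $(\lambda^\pm)^*=\lambda^\pm$, and $\lambda^\pm$ maps $\ran(\K|_{\Gc})$ into $\ran\K$;
\item[(ii)] $\square_1\lambda^\pm=\lambda^\pm\square_1=0$, and $(\lambda^+-\lambda^-)f=\ii\G_1f$ modulo $\ran\K$ for $f\in\cC$;
\item[(iii)] $(f,\lambda^\pm f)\ge0$ for $f\in\cC$;
\item[(iv)] $\WF'(\lambda^\pm)\subset\cN^\pm\times\cN^\pm$, where $\cN^\pm$ are the two halves of the light cone.
\end{itemize}

Murro and Schmid \cite{MS} proved that Maxwell theory has Hadamard states on every globally hyperbolic spacetime. An existence theorem of this kind does not say which state describes a given physical situation. For a black hole formed by collapse, the accepted answer is the \emph{Unruh state} \cite{Un}. It is the vacuum for the affine parameter of the past horizon and contains no radiation coming from infinity. It is the stationary state which carries the Hawking radiation \cite{Ha}, and it underlies the computation of the photon and graviton emission of rotating black holes \cite{Pa,CCH}. For gauge fields, its construction meets three obstacles.
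\begin{enumerate}
\item The fibre metric is indefinite. Positivity becomes visible only in gauges adapted to the horizon and to infinity, and passing to such gauges can leave non-decaying terms for which the covariances diverge.
\item Gravitational perturbations decay only modulo gauge, and the equation $\square_1h=0$ has growing solutions.
\item No Killing field is timelike in the whole exterior of a rotating black hole, and there are trapped light rays which reach neither the horizon nor infinity.
\end{enumerate}
We deal with these problems by working with fluxes of the symplectic current, which are gauge invariant. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(\M,g)$ consist of the exterior, the future event horizon and the interior, up to the inner horizon, of a Kerr black hole with mass $\fm$ and specific angular momentum $|a|<\fm$. Let $\P$ be the Maxwell operator or the linearized Einstein operator. For every $T\ge0$, the forms \eqref{eq:cov} below are the covariances of a stationary, axisymmetric, quasifree Hadamard state on $\mathrm{CCR}(\PS,\q)$. In particular:
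\begin{itemize}
\item[(i)] the Unruh state, which is the case $T=0$, exists and is Hadamard on all of $\M$;
\item[(ii)] if $a=0$ and $T$ is the Hawking temperature $T_H$, one obtains the Hartle--Hawking state, which is Hadamard on $\M$ and KMS at temperature $T_H$ in the exterior.
\end{itemize}
\end{theorem}

\subsection{Structure of the Paper and Main Results}

Section~\ref{sec:setup} describes the two theories and the Kerr geometry, and states the decay theorems that we take from H\"afner--Hintz--Vasy \cite{HHV} and Millet \cite{Mi}. Our covariances are at first defined only on conserved sections, where they have no wavefront set in the usual sense. In Section~\ref{sec:criterion} we define what it means for such a form to be \emph{regular} at a covector (Definition~\ref{def:regular}), and we prove the following criterion.

\begin{theorem}[Gauge-invariant Hadamard criterion]\label{thm:criterion}
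Let $\Lambda^\pm$ be the covariances of a quasifree state, continuous on the conserved sections supported in any fixed compact set. If every bicharacteristic in $\cN^\mp$ contains a point at which $\Lambda^\pm$ is regular, then the state is Hadamard.
\end{theorem}

Sections~\ref{sec:horizon} and~\ref{sec:infinity} study the advanced solution with source $f\in\cC$. On the past horizon $\cH\cong\RR_U\times\Sph^2$ it has a transverse part $\beta_f$. The inward symplectic flux of two such solutions through a large cylinder $\{r=R\}$ has a spectral density $\rho_I(\omega,m;f,f')$, where $\omega\in\RR$ is the frequency and $m\in\ZZ$ the azimuthal number. This density does not depend on $R$, so it measures the radiation entering from infinity.

\begin{theorem}[Flux decomposition]\label{thm:flux}
The quantities $\beta_f$ and $\rho_I(\omega,m;f,f')$ depend only on the classes of $f,f'$ in $\PS$. Moreover:
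\begin{itemize}
\item[(i)] $\beta_f$ vanishes for large $U$ and is $O((\log|U|)^{-3/4})$ as $U\to-\infty$;
\item[(ii)] $\displaystyle \q(f,f')=\int_{\cH}\big(\langle\beta_f,D_U\beta_{f'}\rangle+\langle D_U\beta_f,\beta_{f'}\rangle\big)\,\d U\,\d A+\sum_m\int_\RR\rho_I(\omega,m;f,f')\,\d\omega$;
\item[(iii)] $\omega\,\rho_I(\omega,m;f,f)\ge0$.
\end{itemize}
\end{theorem}

Put $n_T(\omega)=(1-e^{-\omega/T})^{-1}$ for $T>0$, and let $n_0$ be the indicator function of $(0,\infty)$. The state with incoming radiation at temperature $T$ is defined by
\begin{equation}\label{eq:cov}
\Lambda^\pm_T(f,f')=\frac1\pi\int_{\pm k>0}|k|\,\big\langle\hat\beta_f(k),\hat\beta_{f'}(k)\big\rangle_{L^2(\Sph^2)}\,\d k\;\pm\;\sum_m\int_\RR n_T(\pm\omega)\,\rho_I(\omega,m;f,f')\,\d\omega .
\end{equation}
In Section~\ref{sec:states} we show that these forms are finite and satisfy the criterion, which proves Theorem~\ref{thm:main}. The argument needs no analysis of the trapped set. It uses instead that each superradiant frequency is classically forbidden on a whole sphere, so that the flux through this sphere is negligible.

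\subsection*{Bibliographical Remarks}

The algebras we use are those of Fewster--Hunt \cite{FH} and Hack--Schenkel \cite{HS}. Hadamard states for linearized gravity were constructed by G\'erard \cite{Ge1} for compact Cauchy surfaces, and by G\'erard--Molodyk--Wrochna \cite{GMW} on asymptotically flat spacetimes. Like \cite{MS}, these works proceed by complete gauge fixing. Benini--Dappiaggi--Murro \cite{BDM} induced states from null infinity on a subalgebra of radiative observables, for backgrounds without black holes.

The Unruh state was constructed, and shown to be Hadamard, by Dappiaggi--Moretti--Pinamonti \cite{DMP} for the scalar field on Schwarzschild, by G\'erard--H\"afner--Wrochna \cite{GHW} and H\"afner--Klein \cite{HK1} for massless fermions on Kerr, and by Klein \cite{Kl} for the scalar field on Kerr--de~Sitter. For the scalar Hartle--Hawking state see \cite{KW,Sa,Ge2}. Formal mode sums for spin $1$ and $2$ appear in \cite{CCH,IZ}. The closest earlier result is due to H\"afner--Klein \cite{HK2}. They quantize the Teukolsky scalars of spin $0,\pm1,\pm2$ on subextremal Kerr and construct a Hadamard Unruh state on a physical subalgebra of that theory. They leave the construction of states for electromagnetism and linearized gravity themselves as a problem for the future. Our solution does not use their state, Hertz potentials or the Teukolsky--Starobinsky identities.

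Several ideas below come from elsewhere. The horizon covariance is that of Kay--Wald \cite{KW}. Hilbert space valued distributions were used in this context by Strohmaier--Verch--Wollenberg \cite{SVW}. Deducing wavefront bounds from spectral conditions goes back to Sahlmann--Verch \cite{SV}, and it is applied to two Killing fields at once in \cite{GHW,HK1}. That superradiant frequencies are not trapped was discovered by Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRS}. Our horizon gauge and our use of the canonical energy follow Hollands--Wald \cite{HW}, and the positivity of this energy in flat space is due to Brill--Deser \cite{BD}. Lemma~\ref{lem:bog} is of Bogovski\u{\i} type; see \cite{CM}, and \cite{IMOT} for a general theory.

\subsection{General Notation and Conventions}
\begin{itemize}
\item The signature is $(-,+,+,+)$. The set $\cN^\pm$ consists of the null covectors $\xi$ with $\pm\xi(v)>0$ for future-directed timelike $v$.
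\item $\Gamma$, $\Gc$ and $\Gamma_S$ denote smooth sections with arbitrary support, compact support, and support in the compact set $S$. We put $\cC_S=\cC\cap\Gamma_S$.
\item Fibre metrics $\langle\cdot,\cdot\rangle$ and their spacetime integrals $(\cdot,\cdot)$ are antilinear in the first entry.
\item $D_U=-\ii\partial_U$, $D_t=-\ii\cL_{\partial_t}$, $\hat\beta(k)=\int e^{-\ii kU}\beta\,\d U$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.
\item Standard facts on wavefront sets, including the propagation of singularities, are taken from \cite{Ho}.
\end{itemize}

\section{Maxwell Theory and Linearized Gravity on Kerr Spacetimes}\label{sec:setup}

\subsection{The Field Equations and the Symplectic Current}

Let $g$ be Ricci flat. In both theories $\K\colon\Gamma(\V_0)\to\Gamma(\V_1)$ and $\P\colon\Gamma(\V_1)\to\Gamma(\V_1)$.
\begin{itemize}
\item For Maxwell theory, $\V_0$ and $\V_1$ are the complex $0$-forms and $1$-forms, $\K=\d$ and $\P=\delta\d$.
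\item For gravity, $\V_0$ and $\V_1$ are the complex $1$-forms (identified with vector fields) and symmetric $2$-tensors, $\K\zeta=2^{-1/2}\cL_\zeta g$ and $\P=2D_g\mathrm{Ric}$. The metric of $\V_1$ is $\langle h,h'\rangle=\overline{h}_{ab}h'^{ab}-\frac12\overline{\tr h}\,\tr h'$.
\end{itemize}
The other fibre metrics are induced by $g$. Then $\P=\P^*$ and $\P\K=0$. The operators $\square_0=\K^*\K$ and $\square_1=\P+\K\K^*$ equal $-\nabla^a\nabla_a$ up to a curvature term. Their retarded and advanced Green operators $\G^+_i,\G^-_i$ are intertwined by $\K$ and $\K^*$, and $\G_i=\G_i^+-\G_i^-$; see \cite{FH,HS}. In particular $\P\G_1^-f=f$ for $f\in\cC$.

Write $\K=\sigma^a\nabla_a$ and $\sigma(\xi)=\sigma^a\xi_a$. We use two familiar algebraic facts.
\begin{itemize}
\item[(K1)] $\sigma(\xi)$ is injective for $\xi\ne0$. In flat space, the second derivatives of $\zeta$ are constant linear combinations of the first derivatives of $\K\zeta$.
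\item[(K2)] For null $\xi\neq0$, the fibre metric is non-negative on $\ker\sigma(\xi)^*$, with null space $\ran\sigma(\xi)$. The quotient consists of the two transverse polarizations.
\end{itemize}
The symplectic current is
\begin{equation}\label{eq:J}
J^a(h,h')=J_\square^a(h,h')+\ii\big(\langle h,\sigma^a\K^*h'\rangle-\langle\sigma^a\K^*h,h'\rangle\big),\qquad
J^a_\square(h,h')=\ii\big(\langle h,\nabla^ah'\rangle-\langle\nabla^ah,h'\rangle\big).
\end{equation}
It is Hermitian, $J(h,h)=0$ for real $h$, and
\begin{equation}\label{eq:div}
\nabla_aJ^a(h,h')=\ii\big(\langle\P h,h'\rangle-\langle h,\P h'\rangle\big).
\end{equation}

\begin{lemma}\label{lem:gauge}
Suppose that $\supp\zeta$ meets a two-sided hypersurface in a compact set, near which $\P h=0$. Then the flux of $J(\K\zeta,h)$ through the hypersurface vanishes.
\end{lemma}
\begin{proof}
Cut $\zeta$ off to a thin neighbourhood of the hypersurface and integrate \eqref{eq:div} over one side of it.
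\end{proof}

\subsection{The Kerr Geometry}

We may assume $0\le a<\fm$. Let $(t,r,\theta,\varphi)$ be Boyer--Lindquist coordinates, let $r_\pm$ be the roots of $\Delta=r^2-2\fm r+a^2$, and put
\[
\varrho^2=r^2+a^2\cos^2\theta,\quad \Omega(r)=\frac a{r^2+a^2},\quad \Omega_H=\Omega(r_+),\quad \kappa=\frac{r_+-\fm}{r_+^2+a^2},\quad T_H=\frac\kappa{2\pi}.
\]
With $\d r_*=(r^2+a^2)\Delta^{-1}\d r$ and $u=t-r_*$, the Kruskal coordinates are $U=-e^{-\kappa u}$, $V=e^{\kappa(t+r_*)}$ and $(\theta,\varphi_+)\in\Sph^2$, where $\varphi_+=\varphi-\Omega_Ht$. We recall the following facts from \cite[Chapter~3]{ON} and \cite[Appendix~C]{GHW}.

The product $UV$ is a decreasing analytic function of $r$, and $g$ extends analytically to the Kruskal spacetime $\widehat\M=\{r>r_-\}$. This spacetime is globally hyperbolic with Cauchy surface $\{U+V=0\}$. The maps $(U,V,\theta,\varphi_+)\mapsto(\pm V,\pm U,\theta,-\varphi_+)$ are isometries; the upper sign preserves the time orientation and the lower sign reverses it. We set
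\[
\M=\{V>0\},\qquad \MI=\{U<0<V\},\qquad \cH=\{V=0\},\qquad \overline\M=\M\cup\cH .
\]
The regions $\{U<0\}$ and $\{V<0\}$ are past sets, so $\M$ is globally hyperbolic. Green operators applied to sections on $\M$ are extended to $\widehat\M$. The flow $\tau_{s,\psi}$ of $s\partial_t+\psi\partial_\varphi$ is an isometric action of $\RR\times\Sph^1$, and \emph{invariant} always refers to this action.

The hypersurface $\cH$ is null and totally geodesic. Its generators are affinely parametrized by $U$, and the Killing field
\[
X=\partial_t+\Omega_H\partial_\varphi=\kappa(V\partial_V-U\partial_U)
\]
is tangent to them. The induced metric $\gamma$ on the spheres of $\cH$, with area element $\d A$, does not depend on $U$. It is a metric of revolution, round only if $a=0$. Hence each Killing field of $\gamma$ is the restriction of a rotational Killing field of $g$.

At radius $r>r_+$, Carter's vector field $\partial_t+\Omega(r)\partial_\varphi$ has squared length $-\Delta\varrho^2/(r^2+a^2)^2$ and is future-directed. Moreover $\partial_t$ is timelike for $r>2\fm$ and, since $\kappa>0$, $X$ is timelike for $r$ slightly larger than $r_+$.

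\subsection{Decay at Bounded Radius}

Fix $r_0\in(r_-,r_+)$ close to $r_+$. On $\{U<0,\ r\ge r_0\}$ there is a time function $\ft=u+F(r)$, with $F$ smooth, which has spacelike level sets and equals $t$ for large $r$; see \cite[Section~2]{HHV}. Put
\[
W_{t_0}=\{U<0,\ r\ge r_0,\ \ft\le t_0\}.
\]
We measure tensors on $\{U<0\}$ with an invariant Riemannian metric. The notation $h=O(|\ft|^{-p})$ means that $h$ \emph{and each of its covariant derivatives} obey this bound as $\ft\to-\infty$, uniformly for bounded $r$. The following two theorems are our only input on the global dynamics.

\begin{theorem}[H\"afner--Hintz--Vasy; Millet]\label{thm:input}
Consider smooth solutions on $W_{t_0}$ whose data on $\{\ft=t_0\}$ vanish for large $r$.
\begin{itemize}
\item[(i)] Each such solution of the linearized Einstein equations has the form $\dot g+\cL_\zeta g+O(|\ft|^{-7/4})$, where $\dot g$ is a derivative of the Kerr family with respect to its parameters $(\fm,\mathbf a)\in\RR\times\RR^3$.
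\item[(ii)] Each such solution of the Teukolsky equation of spin $\pm1$ is $O(|\ft|^{-7/4})$, in stationary principal null frames which are smooth across $\cH$.
\end{itemize}
\end{theorem}

Part (i) is \cite[Theorems~1.1 and~8.3]{HHV}, with their $\alpha$ close to $1$. Part (ii) is \cite[Theorem~1.2]{Mi}, in the Sobolev space form proved there. Both papers obtain faster rates and allow arbitrarily high Sobolev regularity, which gives the bounds on derivatives. They treat the future, and we have applied the time-reversing isometry.

\begin{proposition}\label{prop:decay}
Let $h$ be a smooth solution of $\P h=0$ on $W_{t_0}$ which vanishes for $r\ge R_0+2|\ft-t_0|$. Then $h+\K\zeta=O(|\ft|^{-7/4})$ for some smooth $\zeta$.
\end{proposition}
\begin{proof}
For gravity we show that $\dot g$ is pure gauge. Each Killing field defines an Abbott--Deser charge \cite{AD}. This is an integral over a sphere, linear in $h$ and $\nabla h$, which for solutions is gauge invariant and depends only on the homology class of the sphere. The charges of $h$ vanish, as one sees on a large sphere. Letting $\ft\to-\infty$ at fixed $r$ shows that those of $\dot g$ vanish too. They are the variations of the mass and of the angular momentum along the rotational Killing fields. Hence $\dot g$ is zero or, if $a\ne0$, an infinitesimal rotation of the axis, which is pure gauge.

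For Maxwell theory let $\mathcal F$ be the self-dual or the anti-self-dual part of $\d h$. It is closed and has zero period over the spheres. Write $\mathcal F=\psi\mathcal F_c+\mathcal F'$. Here $\mathcal F_c$ is the stationary Coulomb field of the same duality, which is closed, non-degenerate and has non-zero period. The form $\mathcal F'$ contains the two extreme components, which solve Teukolsky equations after multiplication by stationary factors. Thus $\mathcal F'=O(|\ft|^{-7/4})$. Since $\d\psi\wedge\mathcal F_c=-\d\mathcal F'$, the same bound holds for $\d\psi$, and then for $\psi$ because the period vanishes. So $\d h=O(|\ft|^{-7/4})$. Hodge theory on the spheres reduces $\d h$, modulo the differential of a decaying form, to a decaying $2$-form in the variables $(\ft,r)$, which we integrate in $r$. This gives a primitive of $\d h$ which is $O(|\ft|^{-7/4})$. It differs from $h$ by an exact form, as $W_{t_0}$ is simply connected.
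\end{proof}

\begin{definition}
A \emph{potential} of $f\in\cC$ is a section $h=\G_1^-f+\K\zeta$ on $\overline\M$ such that $h=O(|\ft|^{-7/4})$, where $\zeta$ is smooth and supported in some $W_{t_0}$.
\end{definition}

Sums and translates of potentials are potentials. For compact $S\subset\M$ the set $J^-(S)\cap\{U+V\ge0\}$ is compact. Therefore a potential has compact support in $(\overline\M\cap\{r\le R\})\setminus\{U<0,\ \ft<t_1\}$, for all $R$ and $t_1$. For $Z\subset\overline\M\cap\{U<0\}$ of bounded radius we put
\[
|h|_Z=\sup_Z\ \langle\ft\rangle^{7/4}\sum_{j\le10}|\nabla^jh|.
\]

\begin{corollary}\label{cor:bound}
Every $f\in\cC$ has a potential. Let $S\subset\M$ be compact and disjoint from $W_{t_0}$, and let $\vartheta(\ft)$ be a smooth function equal to $0$ for $\ft\le t_0-2$ and to $1$ for $\ft\ge t_0-1$. For each $Z$ there is a continuous seminorm $p$ on the smooth sections over $W_{t_0}$ such that
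\begin{equation}\label{eq:open}
\inf_h|h-\vartheta\G_1^-f|_Z\le p(\G_1^-f),\qquad f\in\cC_S,
\end{equation}
where $h$ runs over the potentials of $f$. If $Z=\{R_1\le r\le R_2\}$ with $R_1>r_+$, then $\inf_h|h|_Z\le C\|f\|_{C^s}$ for some $C$ and $s$.
\end{corollary}
\begin{proof}
By finite speed of propagation, Proposition~\ref{prop:decay} applies to $\G_1^-f$, with $R_0$ depending only on $S$ and $t_0$. The solutions $h_0$ considered there form a Fr\'echet space. So do the pairs $(h_0,\zeta)$ with $h_0+\K\zeta=O(|\ft|^{-7/4})$, once the constants in this bound are added as seminorms. The projection $(h_0,\zeta)\mapsto h_0$ is onto, hence open. For $h_0=\G_1^-f$ take $h=h_0+\K((1-\vartheta)\zeta)$. Then $h-\vartheta h_0=(1-\vartheta)(h_0+\K\zeta)-[\K,\vartheta]\zeta$, and \eqref{eq:open} follows. In the last assertion, $\vartheta\G_1^-f$ is supported in a fixed compact part of $Z$.
\end{proof}

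\section{A Gauge-Invariant Criterion for the Hadamard Property}\label{sec:criterion}

For $S\subset\M$ compact and a closed cone $\Theta\subset T^*\M\setminus0$, let $\cE^N_\Theta(S)$ be the space of sections of class $H^{-N}$ with support in $S$ and wavefront set in $\Theta$. It is a Fr\'echet space, with the $H^{-N}$ norm and the usual seminorms expressing rapid decay of localized Fourier transforms outside $\Theta$. By the closed graph theorem, the inclusions of wavefront sets used below come with continuity estimates between such spaces.

\begin{definition}\label{def:regular}
A non-negative form $\Lambda$ on $\cC$ is \emph{regular} at $(x,\xi)$ if $x$ has a compact neighbourhood $S$, and $(x,\xi)$ a closed conic neighbourhood $\Theta$, such that for every $N$ the seminorm $\Lambda(f,f)^{1/2}$ is continuous on $\cC_S$ for the topology of $\cE^N_\Theta(S)$.
\end{definition}

We use the same word for a distribution $\Psi$ with values in a Hilbert space, with the seminorm $\|\Psi f\|$ on $\Gamma_S$. It then means that $(x,-\xi)\notin\WF(\Psi)$. Elliptic regularity and the propagation of singularities hold for such distributions, by pairing with vectors and uniform boundedness; see also \cite{SVW}. To pass from forms on $\cC$ to distributions we need a projection onto $\cC$.

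\begin{lemma}\label{lem:bog}
\begin{itemize}
\item[(i)] Let $O\Subset\M$ be a coordinate ball. The range of $\K^*\colon\Gamma_{\overline O}(\V_1)\to\Gamma_{\overline O}(\V_0)$ is the annihilator of $\ker\K$, and on it $\K^*$ has a continuous linear right inverse $\B_O$.
\item[(ii)] There is a continuous linear map $\B\colon\Gc(\V_0)\to\Gc(\V_1)$ with $\K^*\B\K^*=\K^*$. A smooth section which annihilates $\cC$ lies in $\ran\K$.
\item[(iii)] There is a continuous projection $\Pi$ of $\Gc(\V_1)$ onto $\cC$ which differs from a properly supported pseudodifferential operator of order $0$ by a smoothing operator.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Up to bundle isomorphisms and terms of order zero, $\K^*$ is the coordinate divergence on vector fields or on symmetric matrices. Bogovski\u{\i}'s operator inverts the divergence of vector fields modulo a smoothing operator of rank one, and maps $H^s_{\overline O}$ to $H^{s+1}_{\overline O}$ for all $s$ \cite{CM}. For matrices we apply it twice. Modulo smoothing operators of finite rank, we solve $\partial_aT^{ab}=y^b$ and then $\partial_cA^{cab}=T^{ab}-T^{ba}$, with $A$ skew in $a,b$. Belinfante's expression
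\[
T^{ab}-\tfrac12\partial_c(A^{cab}-A^{acb}-A^{bca})
\]
has the same divergence as $T$ and is symmetric modulo finite rank, and we take its symmetric part. In both theories we obtain $B_0$ such that $B_0$ and $E=\K^*B_0-1$ map $H^s_{\overline O}$ to $H^{s+1}_{\overline O}$ for $s\geq0$.

Now $1+E$ is Fredholm of index zero on $L^2_{\overline O}$. So $1+E+E'$ is invertible for some $E'$ of finite rank with range in $\Gamma_{\overline O}$, and the inverse preserves each $H^s_{\overline O}$. Thus $B_0(1+E+E')^{-1}$ inverts $\K^*$ on a closed subspace of finite codimension in $\Gamma_{\overline O}$. Hence the range of $\K^*$ is closed and admits a continuous right inverse. By the Hahn--Banach theorem it is the annihilator of the solutions of $\K\zeta=0$ on $O$. These are constants or Killing fields. They extend uniquely to $\M$, which is analytic and simply connected \cite{No}.

(ii) Let $\mu y$ be the restriction of $(\cdot,y)$ to the finite-dimensional space $\ker\K$. Take a locally finite cover by balls $O_j$, a subordinate partition of unity $\chi_j$, and right inverses $e_j$ of $\mu$ with values supported in $O_j$. Applying (i) along a chain of overlapping balls gives linear maps $c_j$ into $\Gc(\V_1)$ with $\K^*c_j=e_j-e_1$. Put
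\[
\B=\sum_j\big(\B_{O_j}(1-e_j\mu)+c_j\mu\big)\chi_j .
\]
Then $\K^*\B=1-e_1\mu$ and $\mu\K^*=0$. If $w$ annihilates $\cC$, then $(w,f)=(w,\B\K^*f)$ for all $f$, so $w=\K\B^*w$. The distribution $\B^*w$ is smooth when $w$ is, by (K1).

(iii) Let $\K^\sharp$ be the adjoint of $\K^*$ for auxiliary positive definite fibre metrics. By (K1), $\K^*\K^\sharp$ is elliptic. Let $Q$ be a properly supported parametrix and put $\Pi_1=1-\K^\sharp Q\K^*$. Then $\Pi_1=1$ on $\cC$ and $\K^*\Pi_1$ is smoothing. Take $\Pi=(1-\B\K^*)\Pi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Write $\Lambda^+(f,f')=\langle\Psi f,\Psi f'\rangle$, where $\Psi$ maps $\cC$ to a Hilbert space and $\Psi\P=0$.

\emph{Step 1.} The distribution $\Psi\Pi$ is regular wherever $\Lambda^+$ is. Indeed, take $S$ as in Definition~\ref{def:regular}, a ball with $x\in O\Subset S$, and $\chi\in C_{\mathrm c}^\infty(O)$ equal to $1$ near $x$. For $f$ supported close to $x$, the section
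\[
f_1=\chi\Pi f-\B_O\K^*(\chi\Pi f)
\]
belongs to $\cC_S$. Since $\K^*(\chi\Pi f)=[\K^*,\chi]\Pi f$, the map $f\mapsto\Pi f-f_1\in\cC$ is smoothing. So both terms of $\Psi\Pi f=\Psi f_1+\Psi(\Pi f-f_1)$ have the required continuity.

\emph{Step 2.} Let $\chi$ now be a smooth function which vanishes in the past of one Cauchy surface of $\M$ and equals $1$ in the future of another. The operator $L_\chi=\chi\G_0^-+(1-\chi)\G_0^+$ preserves $\Gc$ and satisfies $L_\chi\square_0=1$. It moves singularities only along bicharacteristics, towards and within the slab between the two surfaces. Put
\[
\Pi_\chi=\Pi(1-\K L_\chi\K^*).
\]
This is a projection onto $\cC$ with $\Pi_\chi\K=0$. Hence $\Psi\Pi_\chi\square_1=\Psi\P=0$.

Suppose that $\Lambda^+$ is regular at $(x,\xi)\in\cN^-$. If the slab is a sufficiently thin neighbourhood of a Cauchy surface through $x$, Step 1 shows that $\Psi\Pi_\chi$ is regular at $(x,\xi)$. By the propagation of singularities it is regular along the whole bicharacteristic, and so is its restriction $\Lambda^+$. By the hypothesis and Step 1, $\Psi\Pi$ is therefore regular on all of $\cN^-$. Now fix one $\chi$. Then $\Psi\Pi_\chi$ is regular on $\cN^-$, and it is regular off the light cone by ellipticity. The same reasoning applies to $\Lambda^-$, with $\cN^+$ and $\cN^-$ exchanged.

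\emph{Step 3.} Define $(f,\lambda^\pm f')=\Lambda^\pm(\Pi_\chi f,\Pi_\chi f')$ for all test sections. The Cauchy--Schwarz inequality gives
\[
\WF'(\lambda^\pm)\subset(\cN^\pm\cup0)\times(\cN^\pm\cup0).
\]
The two wavefront sets are thus disjoint, so each lies in that of $\lambda^+-\lambda^-=\ii\Pi_\chi^*\G_1\Pi_\chi$. This operator is composed of pseudodifferential, smoothing and Green operators, so neither component of a point in its wavefront set is zero. This proves (iv), and shows that $\lambda^\pm$ maps $\Gc$ continuously to $\Gamma$. By construction $\lambda^\pm$ is Hermitian and non-negative, and $\lambda^\pm\K=0$, $\lambda^\pm\square_1=0$. Finally, for $f\in\cC$ the smooth section $(\lambda^+-\lambda^--\ii\G_1)f$ annihilates $\cC$, so it lies in $\ran\K$ by Lemma~\ref{lem:bog}.
\end{proof}

\section{The Flux through the Past Horizon}\label{sec:horizon}

\subsection{The Horizon Gauge}

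We say that $h$ is in \emph{horizon gauge} if $\partial_U\lrcorner\,h=0$ on $\cH$ and, for gravity, also $\tr h=0$ on $\cH$. Let $\beta$ denote the pull-back of $h$ to the spheres of $\cH$, measured with the positive definite metric $\gamma$. For two sections in horizon gauge, the terms of \eqref{eq:J} containing $\sigma^a$ do not contribute to $g(J,\partial_U)$. Since the coordinate fields $\partial_A$ of $\Sph^2$ are parallel along the generators modulo $\partial_U$, the density of the future-directed flux with respect to $\d U\d A$ is
\begin{equation}\label{eq:density}
-g(J(h,h'),\partial_U)=\langle\beta,D_U\beta'\rangle+\langle D_U\beta,\beta'\rangle .
\end{equation}
The main point of the next proposition is that $\beta_f$ tends to zero at \emph{both} ends of $\cH$. Otherwise the first integral in \eqref{eq:cov} would diverge at $k=0$.

\begin{proposition}\label{prop:horizon}
Let $h$ be a potential of $f\in\cC$, vanishing near $\cH\cap\{U\ge U_0\}$. There is $\zeta=O(|\ft|^{-3/4})$, defined near $\cH$, such that $h+\K\zeta$ is in horizon gauge. Its pull-back $\beta_f$ has the following properties.
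\begin{itemize}
\item[(i)] $\beta_f=0$ for $U\ge U_0$.
\item[(ii)] $\partial_U^2\beta_f=\cA\G_1^-f$, where $\cA$ is restriction to $\cH$ followed by a differential operator, and $\cA\K=0$. In particular $\beta_f$ does not depend on the choice of $h$.
\item[(iii)] For each $u_1$ and all $u\le u_1$, one has $|\beta_f|+|\partial_u\beta_f|\le C_{u_1}\langle u\rangle^{-3/4}|h|_{\cH\cap\{u\le u_1\}}$.
\item[(iv)] If $h'$ is a potential of $f'$, the flux of $J(h,h')$ through $\cH$ equals
\[
\q_H(f,f'):=\int_\cH\big(\langle\beta_f,D_U\beta_{f'}\rangle+\langle D_U\beta_f,\beta_{f'}\rangle\big)\,\d U\,\d A .
\]
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that all sections are real. For gravity we absorb the factor $2^{-1/2}$ into $\zeta$. Put $\tilde h=h+\K\zeta$.

\emph{Step 1: transport equations.} For Maxwell theory take $\zeta=-\int_{-\infty}^Uh_U\,\d U$, independent of $V$. Then $\partial_U\beta_A=(\d h)_{UA}$, which gives the bound on $\zeta$, the operator $\cA$ and (iii).

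For gravity, let $D$ be the connection of $\gamma$. On $\cH$ we have $\nabla_A\partial_U=\varpi_A\partial_U$ and $\nabla_A\nabla_BU=Ub_{AB}$. Here $\varpi$ and $b$ do not depend on $U$, by smoothness and invariance under the flow of $X$. With $\phi=g(\zeta,\partial_U)$, the tangential components of $\tilde h$ are
\begin{equation}\label{eq:transport}
\begin{gathered}
\tilde h_{UU}=h_{UU}+2\partial_U\phi,\qquad \tilde h_{UA}=h_{UA}+\partial_U\zeta_A+(D_A-2\varpi_A)\phi,\\
\beta_{AB}=h_{AB}+D_A\zeta_B+D_B\zeta_A+2U\phi\,b_{AB}.
\end{gathered}
\end{equation}
We make the first two vanish by integrating from $U=-\infty$. As $U\partial_U=-\kappa^{-1}\partial_u$, this gives $U\phi=O(|u|^{-7/4})$ and $\zeta_A=O(|u|^{-3/4})$, and (iii) follows. We realize these components by a vector field
\[
\zeta=Y^A\partial_A+(\psi+Vw)\partial_V
\]
with coefficients $Y,\psi,w$ independent of $V$. On $\cH$ the term with $w$ changes only $\tilde h_{UV}$, by $wg_{UV}$, so a unique $w$ makes this component vanish too. The fields $\partial_A$, $U^{-1}\partial_V$ and $V\partial_V$ commute with $X$, so $\zeta=O(|\ft|^{-3/4})$.

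Differentiate the last equation of \eqref{eq:transport} twice in $U$ and use $\tilde h_{UU}=\tilde h_{UA}=0$. This eliminates $\phi$ and $\zeta_A$, and gives $\partial_U^2\beta=\cA h$ for \emph{any} solution of the transport equations. Taking $h=\K\zeta'$ and $\zeta=-\zeta'$ shows that $\cA\K=0$.

\emph{Step 2: the trace, for gravity.} For $g+\epsilon\tilde h$ the hypersurface $\cH$ is still null, with generator $\partial_U$. Its expansion, shear and inaffinity are $O(\epsilon)$. To first order, Raychaudhuri's equation therefore reads $\frac12\partial_U^2\tr_\gamma\beta=-D_g\mathrm{Ric}(\tilde h)_{UU}=0$. Since $\beta\to0$ as $U\to-\infty$, we get $\tr\tilde h=\tr_\gamma\beta=0$. So $\tilde h$ is in horizon gauge.

For $U\ge U_0$ the function $\phi$ does not depend on $U$, and $\partial_U\tr_\gamma\beta=0$ becomes
\begin{equation}\label{eq:shock}
-D^A(D_A-2\varpi_A)\phi+c\,\phi=0,\qquad c=\tr_\gamma b .
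\end{equation}
For $a=0$ this is the shock wave equation of Dray and 't~Hooft \cite{DH}. To compute $c$, work on $\cH\cap\{U<0\}$ and let $l$ be the null normal of the spheres with $g(l,X)=1$. From $Xu=1$ and $\nabla_XX=-\kappa X$ we get $l(u)=\frac12g(\nabla u,\nabla u)$ and $\nabla^2u(l,X)=-(\nabla_lX)u=-\kappa\,l(u)$. The Kerr metric gives $\nabla^a\nabla_au=-2r/\varrho^2$ and $g(\nabla u,\nabla u)=a^2\sin^2\theta/\varrho^2$. Hence
\[
c=-\kappa\tr_\gamma\nabla^2u=-\kappa\big(\nabla^a\nabla_au+\kappa\,g(\nabla u,\nabla u)\big)=\frac{\kappa\,(2r_+-\kappa a^2\sin^2\theta)}{\varrho^2},
\]
which is positive because $0<\kappa$ and $\kappa a^2<r_+$. The transpose $-D^AD_A-2\varpi^AD_A+c$ of the operator in \eqref{eq:shock} is injective by the maximum principle, and the index is zero. Thus $\phi=0$ for $U\ge U_0$. There $\psi=0$, and $Y,w$ do not depend on $U$.

\emph{Step 3: absence of memory.} In both theories, $\zeta$ now agrees for $U\ge U_0$ with a gauge parameter $\eta$ whose coefficients depend only on the point of $\Sph^2$. Extend $\eta$ in this way along all of $\cH$. Then $\eta=O(1)$, and $\K\eta$ is in horizon gauge with a pull-back $\beta_\infty$ independent of $U$.

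Let $\Phi_\cH$ denote the flux of $J$ through $\cH$, as an improper integral. Cutting off over a unit interval of $u$ and using Lemma~\ref{lem:gauge}, we obtain the following rule. If $\P h_1=0$ near $\cH$, then $\Phi_\cH(\K\zeta_1,h_1)=0$, provided that both $\zeta_1$ and $h_1$ are $O(1)$, one of them is $O(|\ft|^{-3/4})$, and one of them vanishes for large $U$. Therefore
\[
\Phi_\cH(\tilde h,\K\eta)=\Phi_\cH(h,\K\eta)+\Phi_\cH(\K\zeta,\K(\eta-\zeta))+\Phi_\cH(\K\zeta,\K\zeta)=0,
\]
where the last term vanishes because $\zeta$ is real. On the other hand, \eqref{eq:density} gives
\[
\Phi_\cH(\tilde h,\K\eta)=\ii\int_\cH\langle\partial_U\beta_f,\beta_\infty\rangle\,\d U\d A=\ii\|\beta_\infty\|^2_{L^2(\Sph^2)} .
\]
So $\beta_\infty=0$. This proves (i), and completes the proof of (ii).

It also shows that $\eta\in\ker\K$. For Maxwell theory $\eta$ is constant. For gravity $Y$ is a Killing field of $\gamma$, hence of $g$, and then $w=0$. Thus $\tilde h=h+\K(\zeta-\eta)$, where $\zeta-\eta$ is $O(1)$ and vanishes for large $U$. Two applications of the rule give $\Phi_\cH(h,h')=\Phi_\cH(\tilde h,\tilde h')$, which is (iv).
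\end{proof}

\subsection{Spectral Densities and the Commutator}

A section on $\MI$ has \emph{type} $(\omega,m)$ if $\tau_{s,\psi}^*$ multiplies it by $e^{\ii(\omega s-m\psi)}$. For two solutions $w,w'$ of the same type, $J(w,w')$ is invariant. We denote by $j_R(w,w')$ its inward flux through $\{r=R\}$ per unit time. It does not depend on $R$ within a shell where the field equation holds. It is also unchanged by gauge transformations of the same type, as one sees by cutting them off in $r$.

A potential $h$ has the Fourier components
\[
h_{\omega,m}=\frac1{2\pi}\int_\RR\int_0^{2\pi}e^{-\ii(\omega s-m\psi)}\tau_{s,\psi}^*h\,\d\psi\,\d s
\]
on $\MI$. Let $h,h'$ be potentials of $f,f'$. For $R>r_+$ exceeding the values of $r$ on the supports of $f$ and $f'$, put
\begin{equation}\label{eq:rhoI}
\rho_I(\omega,m;f,f')=\frac1{2\pi}\,j_R(h_{\omega,m},h'_{\omega,m}).
\end{equation}
If $f,f'$ are supported in $\{r>R\}$ for some $R>r_+$, put
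\begin{equation}\label{eq:rhoH}
\rho_H(\omega,m;f,f')=-\frac1{2\pi}\,j_R(h_{\omega,m},h'_{\omega,m}).
\end{equation}
The function $\langle t\rangle^{1/2-7/4}$ is integrable. Hence, for $f=f'$ and $Z=\{r=R\}$, both densities satisfy
\begin{equation}\label{eq:holder}
|\rho(\omega,m)|\le C\langle(\omega,m)\rangle^{-4}|h|_Z^2,\qquad
|\rho(\omega,m)-\rho(\omega',m)|\le C|\omega-\omega'|^{1/2}\langle m\rangle^{-4}|h|_Z^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:flux}, except for (iii)]
Part (i) is contained in Proposition~\ref{prop:horizon}. Take $R$ as in \eqref{eq:rhoI} and integrate \eqref{eq:div} over $(\overline\M\cap\{r\le R\})\setminus W_{t_1}$, for $t_1\to-\infty$. Since $f$ and $f'$ are conserved, the integral is
\[
\ii\big((f,\G_1^-f')-(\G_1^-f,f')\big)=-\q(f,f').
\]
The flux through $\{\ft=t_1\}$ tends to zero. So $\q-\q_H$ is the inward flux through $\{r=R\}$. Applying this to $\tau^*_{s,\psi}h'$ and using Plancherel's theorem, we get
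\begin{equation}\label{eq:planch}
(\q-\q_H)(f,\tau_{s,\psi}^*f')=\sum_m\int e^{\ii(\omega s-m\psi)}\rho_I(\omega,m;f,f')\,\d\omega .
\end{equation}
This proves (ii). It also shows that $\rho_I$ depends neither on $R$ nor on the potentials. If $f=\P y$ with $y\in\Gc$, then $\G_1^-f=y-\K\G_0^-\K^*y$ is pure gauge near $\cH$, so $\beta_f=0$ by Proposition~\ref{prop:horizon}. Then the left side of \eqref{eq:planch} vanishes, and so does $\rho_I$.
\end{proof}

In the situation of \eqref{eq:rhoH} there are no sources in $\{r\le R\}$, and the same integration gives
\begin{equation}\label{eq:planchH}
\q_H(f,\tau_{s,\psi}^*f')=\sum_m\int e^{\ii(\omega s-m\psi)}\rho_H(\omega,m;f,f')\,\d\omega .
\end{equation}
So $\rho_H$ is independent of all choices as well.

Let $\alpha(\omega,m)$ be the Fourier transform of a compactly supported distribution on $\RR\times\Sph^1$. We write $\alpha(D)$ for the corresponding average of the operators $\tau^*_{s,\psi}$, which multiplies sections of type $(\omega,m)$ by $\alpha(\omega,m)$. It preserves $\cC$ and the radial range of supports, and it maps potentials to potentials. Thus both densities satisfy
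\begin{equation}\label{eq:mult}
\rho\big(\,\cdot\,;\alpha(D)f,\alpha'(D)f\big)=\overline\alpha\,\alpha'\,\rho(\,\cdot\,;f,f).
\end{equation}

\section{Positivity of the Flux from Infinity}\label{sec:infinity}

We have no bounds on the potentials as $r\to\infty$. To find the sign of $\rho_I$, we compare the energy that enters through a large cylinder with the energy outside it at very early times. We begin with a lower bound for the latter which needs no control of the gauge.

\subsection{The Canonical Energy Far from the Black Hole}

Let $\f=(v,\cL_{\partial_t}v)|_{t=0}$ be smooth Cauchy data, compactly supported in $\MI$, of a solution of $\square_1v=0$. Let $\z$ be such data for a solution of $\square_0\zeta=0$. As in \cite{GW,MS}, $\K_\Sigma\z$ and $\K_\Sigma^\dagger\f$ denote the Cauchy data of $\K\zeta$ and $\K^*v$. Both maps are differential operators, and $\K_\Sigma^\dagger\K_\Sigma=0$.

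The \emph{canonical energy} $E(\f)$ is the flux of $J_\square(v,D_tv)$ through $\{t=0\}$. It is a Hermitian form. The operators $\K_\Sigma$ and $\K_\Sigma^\dagger$ are adjoint with respect to the fluxes of $J_\square$ on $\V_0$ and $\V_1$. Therefore
\begin{equation}\label{eq:Egauge}
E(\f-\K_\Sigma\z)=E(\f)-2\operatorname{Re}b(\K_\Sigma^\dagger\f,\z),
\end{equation}
where $b(\K_\Sigma^\dagger\f,\z)$ is the flux of $J_\square(\K^*v,D_t\zeta)$.

\begin{lemma}\label{lem:far}
For every sufficiently large $R$ there are a constant $C$ and a linear map $\ell$, from the data compactly supported in $\{r>R\}$ to $\CC^{16}$, with the following property. If $\ell(\f)=0$ and $\K_\Sigma^\dagger\f$ is supported in $\{r\le3R\}$, then
\[
E(\f)\ge-C\|\f\|^2_{H^2\times H^1(r<4R)} .
\]
\end{lemma}
\begin{proof}
Rescale so that $R=1$; the mass becomes a small number $\epsilon$. In the Cartesian coordinates associated with $(r,\theta,\varphi)$, the $j$-th derivatives of the difference between $g$ and the Minkowski metric are $O(\epsilon r^{-1-j})$ for $r\ge1$. We extend data by zero to $\RR^3$, mark flat operators by a superscript $0$, and write $B_\lambda$ for the ball of radius $\lambda$. For fields, gauge parameters and values $\fc$ of $\K_\Sigma^\dagger$ we use the norms
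\[
\|\f\|^2=\|\partial\f_0\|_{L^2}^2+\|\f_1\|_{L^2}^2,\qquad
\|\z\|^2=\|\partial^2\z_0\|_{L^2}^2+\|\partial\z_1\|_{L^2}^2,\qquad
\|\fc\|^2=\|\fc_0\|_{L^2}^2+\|\fc_1\|_{\dot H^{-1}}^2 .
\]
For data compactly supported in $\{r>1\}$, Hardy's inequalities bound $r^{-1}\f_0$ and $r^{-2}\z_0$, $r^{-1}\partial\z_0$, $r^{-1}\z_1$ in $L^2$ by these norms. Hence, after one integration by parts in $E$,
\begin{equation}\label{eq:pert}
|E(\f)-E^0(\f)|\le C\epsilon\|\f\|^2,\quad
\|(\K_\Sigma-\K_\Sigma^0)\z\|\le C\epsilon\|\z\|,\quad
\|(\K_\Sigma^\dagger-\K_\Sigma^{\dagger0})\f\|\le C\epsilon\|\f\| .
\end{equation}
These bounds extend to the closures of the spaces of such data. All constants in this proof are independent of $\epsilon$.

\emph{Step 1: flat space.} A flat solution has Fourier amplitudes $A_\pm(k)$ at the null covectors $\xi=(\pm|k|,k)$. Up to a common factor, $\|\f\|^2=\sum_\pm\int|k|^2|A_\pm|^2$ and $E^0(\f)=\sum_\pm\int|k|^2\langle A_\pm,A_\pm\rangle$. Split the fibre orthogonally for the Euclidean metric into $\ran\sigma(\xi)$, its complement in $\ker\sigma(\xi)^*$, and the complement of $\ker\sigma(\xi)^*$. By (K1) and (K2), this gives a bounded linear decomposition of all data of finite norm,
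\begin{equation}\label{eq:flat}
\f=\K_\Sigma^0\z+\f^{\mathrm{ph}}+\f^\perp,\qquad
\|\f^\perp\|\le C\|\K_\Sigma^{\dagger0}\f\|,\qquad
E^0(\f)\ge c\|\f^{\mathrm{ph}}\|^2-C\|\f^\perp\|\,\|\f\| .
\end{equation}
Here $\partial\z_0,\z_1\in\dot H^1(\RR^3)$, $\|\z\|\le C\|\f\|$, and we normalize $\z_0$ to have mean zero on $B_1$. Let $\ell^0(\f)$ be the means of $\partial\z_0$ and $\z_1$ over $B_1$. These are at most $16$ numbers. By (K1) we also have the pointwise bound
\begin{equation}\label{eq:korn}
|\partial^2\z_0|+|\partial\z_1|\le C\big(|\partial(\K_\Sigma^0\z)_0|+|(\K_\Sigma^0\z)_1|\big).
\end{equation}

\emph{Step 2: the smallest representative.} Let $\mathcal G$ be the closure of the space of all $\K_\Sigma\z$ with $\z$ compactly supported in $\{r>1\}$. Given $\f$, let $\f_*$ be its projection orthogonal to $\mathcal G$, and define $\ell(\f)=\ell^0(\f_*)$. Then $\f_*$ vanishes on $B_1$, and $\K_\Sigma^\dagger\f_*=\K_\Sigma^\dagger\f=:\fc$.

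Suppose $\ell(\f)=0$. Decompose $\f_*$ by \eqref{eq:flat} and put $\delta=\|\f_*^{\mathrm{ph}}\|+\|\f_*^\perp\|$. On $B_1$ we have $\K_\Sigma^0\z=-\f_*^{\mathrm{ph}}-\f_*^\perp$. So \eqref{eq:korn} and Poincar\'e's inequality give $\|\z\|_{H^2\times H^1(B_1)}\le C\delta$. Subtracting a compactly supported Sobolev extension of $\z|_{B_1}$, we obtain $\z'$ which vanishes on $B_1$ and satisfies $\|\z-\z'\|\le C\delta$. By Hardy's inequalities we may cut $\z'$ off at infinity, and after dilating and mollifying we see that $\K_\Sigma\z'\in\mathcal G$. Since $\f_*\perp\mathcal G$,
\[
\|\f_*\|\le\|\f_*-\K_\Sigma\z'\|\le C\delta+C\epsilon\|\f_*\| .
\]
Also $\|\f_*^\perp\|\le C\|\fc\|+C\epsilon\|\f_*\|$. For small $\epsilon$ we conclude that $\|\f_*\|\le C(\|\f_*^{\mathrm{ph}}\|+\|\fc\|)$. Now \eqref{eq:pert} and \eqref{eq:flat} give, with a new $c>0$,
\begin{equation}\label{eq:coercive}
E(\f_*)\ge c\|\f_*\|^2-C\|\fc\|^2 .
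\end{equation}

\emph{Step 3: return to $\f$.} Write $[\,\cdot\,]$ for the norm of $H^2\times H^1(B_4)$, and let $\f_*=\lim(\f-\K_\Sigma\z^n)$ with $\z^n$ compactly supported in $\{r>1\}$. As $\z^n$ vanishes on $B_1$, \eqref{eq:korn} and Poincar\'e's inequality bound $[\z^n]$ by the energy norm of $\K_\Sigma^0\z^n$ on $B_4$. Replacing $\K^0_\Sigma$ by $\K_\Sigma$ costs $C\epsilon[\z^n]$, which can be absorbed. Hence $\limsup\,[\z^n]\le C([\f]+\|\f_*\|)$. Since $\fc$ is supported in $\overline{B_3}$, we have $\|\fc\|\le C[\f]$ and $|b(\fc,\z^n)|\le C[\f][\z^n]$. By \eqref{eq:Egauge} and \eqref{eq:coercive},
\[
E(\f)\ge c\|\f_*\|^2-C[\f]\,\|\f_*\|-C[\f]^2\ge-C'[\f]^2. \qedhere
\]
\end{proof}

\subsection{The Sign of the Spectral Density}

\begin{proof}[Proof of Theorem~\ref{thm:flux}(iii)]
Consider the Hermitian form $e(f)=\sum_m\int\omega\rho_I(\omega,m;f,f)\,\d\omega$. We first show that it is not negative definite on any subspace $\cC'\subset\cC$ of dimension $17$.

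Choose potentials $h$ depending linearly on $f\in\cC'$. Take $R$ as in Lemma~\ref{lem:far}, and so large that all $f\in\cC'$ are supported in $\{r<R\}$. Cut off the gauge parameters of the potentials in $\{r>5R\}$. This does not change $h$ for $r\le5R$, and $h$ now vanishes for large $r$ on each slice $\{t=t_1\}$. Put $w=\chi(r)h$, where $\chi=0$ for $r\le2R$ and $\chi=1$ for $r\ge3R$. Then $\P w$ is supported in $\{2R\le r\le3R\}$.

Let $\Phi_{t_1}$ be the flux of $J$ through $\{t=t_1\}$. The errors $o(1)$ below refer to $t_1\to-\infty$, and are uniform on the unit sphere of $\cC'$. By Plancherel's theorem, $e(f)$ is the inward flux of $J(h,D_th)$ through $\{r=3R\}$. Integrating \eqref{eq:div} over $\{r\ge3R,\ t\ge t_1\}$ gives
\[
\Phi_{t_1}(w,D_tw)=e(f)+o(1).
\]

Solve $\square_0\zeta=-\K^*w$ with zero data at $t=t_1$, and put $w'=w+\K\zeta$. Then $\K^*w'=0$ and $\square_1w'=\P w$. On the slice, all derivatives of $\zeta$ are stationary differential expressions in $w$. So they are $o(1)$ for $r\le4R$. Split $\zeta$ into parts supported in $\{r>3R\}$ and in $\{r<4R\}$, and apply Lemma~\ref{lem:gauge} to the first. We obtain $\Phi_{t_1}(w',D_tw')=e(f)+o(1)$. In this flux $J=J_\square$, because $\K^*w'=0$.

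Let $\f_{t_1}$ be the Cauchy data of $w'$, and let $v$ solve $\square_1v=0$ with these data. On the slice, all derivatives of $w'-v$ are differential expressions in $\P w$. They are therefore $o(1)$ and supported in $\{r\le3R\}$. After a time translation we have found data $\f_{t_1}$, linear in $f$ and compactly supported in $\{r>R\}$, such that
\[
E(\f_{t_1})=e(f)+o(1),\qquad \supp\K_\Sigma^\dagger\f_{t_1}\subset\{r\le3R\},\qquad \|\f_{t_1}\|_{H^2\times H^1(r<4R)}=o(1).
\]
For each $t_1$ there is a unit vector $f\in\cC'$ with $\ell(\f_{t_1})=0$, and for it Lemma~\ref{lem:far} gives $e(f)\ge-o(1)$. Thus $e$ is not negative definite on $\cC'$.

Now suppose that $\omega\rho_I(\omega,m;f,f)<0$ at some point, and hence on an interval of frequencies. Take $17$ non-zero continuous functions $\alpha_j$ on $\RR\times\ZZ$ with disjoint supports in this interval. The matrix $\sum_m\int\overline\alpha_i\alpha_j\,\omega\rho_I\,\d\omega$ is negative definite. Since $\omega\rho_I$ is integrable, it remains so when the $\alpha_j$ are approximated uniformly by Fourier transforms of test functions on $\RR\times\Sph^1$. By \eqref{eq:mult}, the sections $\alpha_j(D)f$ then span a space of dimension $17$ on which $e$ is negative definite. This is a contradiction.
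\end{proof}

\section{The Unruh State and its Hadamard Property}\label{sec:states}

\subsection{Construction of the States}

Write \eqref{eq:cov} as $\Lambda_T^\pm=\Lambda_H^\pm+\Lambda_I^\pm$. Since $\beta_f$ decays slowly in $U$, the first term needs an interpretation. Let $\beta$ be compactly supported in $\{U<0\}$, and let $\check\beta(\nu)$ be its Fourier transform with respect to $u$. Then
\begin{equation}\label{eq:thermal}
\int_{\pm k>0}|k|\,\|\hat\beta(k)\|^2\,\d k=\pm\int_\RR\nu\,n_{T_H}(\pm\nu)\,\|\check\beta(\nu)\|^2\,\d\nu .
\end{equation}
This is the classical identity behind the Unruh effect \cite{KW,DMP}. It follows by Fourier transformation from
\[
\frac{\d U\,\d U'}{(U-U'\pm\ii0)^2}=\frac{\kappa^2\,\d u\,\d u'}{4\sinh^2(\kappa(u-u'\pm\ii0)/2)} .
\]
The right side of \eqref{eq:thermal} is bounded by the squared norm of $H^1(\RR_u;L^2(\Sph^2))$, and by Proposition~\ref{prop:horizon}(iii) the tail of $\beta_f$ belongs to this space. We define $\Lambda_H^\pm$ by cutting $\beta_f$ off at $u=u_2$ and letting $u_2\to-\infty$. The limit exists, is non-negative, and satisfies $\Lambda_H^+-\Lambda_H^-=\q_H$.

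By Theorem~\ref{thm:flux}(iii) and continuity, $\rho_I(0,m;f,f)=0$. So \eqref{eq:holder} shows that $\pm n_T(\pm\omega)\rho_I$ is integrable, and it is non-negative. As $n_T(\omega)+n_T(-\omega)=1$ for $\omega\neq0$, Theorem~\ref{thm:flux} gives the following.

\begin{proposition}\label{prop:state}
The forms $\Lambda_T^\pm$ are the covariances of an invariant quasifree state on $\mathrm{CCR}(\PS,\q)$. They are continuous on each $\cC_S$, and $\Lambda_T^-(f,f)=\Lambda_T^+(\overline f,\overline f)$. If $f$ is supported in $\MI$, then $(\omega-m\Omega_H)\rho_H(\omega,m;f,f)\ge0$ and
\begin{equation}\label{eq:exterior}
\Lambda_T^\pm(f,f)=\pm\sum_m\int\Big(n_{T_H}\big({\pm(\omega-m\Omega_H)}\big)\,\rho_H+n_T(\pm\omega)\,\rho_I\Big)\d\omega .
\end{equation}
\end{proposition}
\begin{proof}
Positivity, the commutation relation and the passage to $\PS$ were just shown. The symmetries act on $\beta_f$ by rotations and by dilations of $U$, and on $h_{\omega,m}$ by phases, so the forms are invariant. Complex conjugation reverses $k$ and $(\omega,m)$ and changes the sign of $J$. Continuity follows from Corollary~\ref{cor:bound}, Proposition~\ref{prop:horizon}(i)--(iii) and \eqref{eq:holder}.

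If $f$ is supported in $\MI$, we can take $U_0<0$ in Proposition~\ref{prop:horizon}. On $\cH\cap\{U<0\}$ we have $X=\partial_u$, so the type $(\omega,m)$ corresponds to $\nu=\omega-m\Omega_H$. Comparing \eqref{eq:planchH} with the definition of $\q_H$ gives $\rho_H=\pi^{-1}\nu\|\check\beta_{f,m}(\nu)\|^2$ almost everywhere, where $\beta_{f,m}$ is the $m$-th azimuthal component. Now \eqref{eq:exterior} follows from \eqref{eq:thermal}.
\end{proof}

\begin{remark}
For $T=0$, formula \eqref{eq:exterior} is Hawking's spectrum for photons and gravitons. The modes leaving the horizon are thermal at temperature $T_H$ with respect to $\omega-m\Omega_H$, and the modes arriving from infinity are empty.
\end{remark}

\subsection{Regularity in the Exterior}

We need two lemmas. The first says that almost no flux tunnels through a sphere on which the frequency is classically forbidden. Its norms are taken over a slice $\{t=\mathrm{const}\}$, with invariant positive definite metrics, and $\nabla$ includes the time derivative.

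\begin{lemma}\label{lem:wall}
Suppose that $X'=\partial_t+\Omega'\partial_\varphi$ is timelike on $\{r=r_1\}$, where $r_1>r_+$. Let $Z$ be a sufficiently thin shell around this cylinder. There are $\epsilon>0$ and constants $C_N$ such that every smooth solution of $\P w=0$ on $Z$, of type $(\omega,m)$ with $|\omega-m\Omega'|\le\epsilon|m|$, satisfies
\[
|j_{r_1}(w,w)|\le C_N\langle m\rangle^{-N}\|w\|^2_{H^1(Z)}\qquad\text{for all }N.
\]
\end{lemma}
\begin{proof}
Averaging the flux over the radius gives the bound with $N=0$, so we may assume that $|m|$ is large. On $Z$ the tensor $g^{-1}+2|g(X',X')|^{-1}X'\otimes X'$ is positive definite. For $y$ of type $(\omega,m)$ vanishing on $\partial Z$, integration by parts gives
\[
\operatorname{Re}\langle y,\square_iy\rangle_{L^2}\ge c\|\nabla y\|^2-C\|\cL_{X'}y\|^2-C\|y\|^2 .
\]
Here $\|\cL_{X'}y\|\le\epsilon|m|\,\|y\|$ and $|m|\,\|y\|=\|\cL_{\partial_\varphi}y\|\le C(\|\nabla y\|+\|y\|)$. So for small $\epsilon$ and large $|m|$,
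\begin{equation}\label{eq:garding}
\operatorname{Re}\langle y,\square_iy\rangle_{L^2}\ge c'\big(\|\nabla y\|^2+m^2\|y\|^2\big).
\end{equation}
By the Lax--Milgram lemma, $\square_0\zeta=-\K^*w$ has a solution of type $(\omega,m)$ with Dirichlet conditions and $\|\zeta\|_{H^1}\le C\|w\|_{H^1}$. It is smooth in the interior, because on sections of this type $\square_0$ agrees with an elliptic operator. The section $w'=w+\K\zeta$ has the same flux as $w$, and it satisfies $\square_1w'=0$ and $\|w'\|\le C\|w\|_{H^1}$. Applying \eqref{eq:garding} to $\chi(r)w'$ gives Caccioppoli's inequality
\[
\|\nabla(\chi w')\|^2+m^2\|\chi w'\|^2\le C\|w'\|^2_{L^2(\supp\chi)} .
\]
By iteration, the $H^1$ norm of $w'$ on a smaller shell is at most $C_N|m|^{-N}\|w\|_{H^1}$. Now average the flux over that shell.
\end{proof}

The second lemma turns spectral bounds into regularity. Let $Y_1,\dots,Y_d$, with $d\in\{1,2\}$, be constant linear combinations of $\partial_t$ and $\partial_\varphi$. Let $\eta(\omega,m)\in\RR^d$ be the eigenvalues of the operators $-\ii\cL_{Y_j}$ on sections of type $(\omega,m)$.

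\begin{lemma}\label{lem:spectral}
Suppose that the $Y_j$ are linearly independent at $x\in\MI$, and let $\Xi\subset\RR^d\setminus0$ be an open cone containing $(\xi(Y_j))_j$. Let $\Lambda(f,f)$ be the total mass of a positive measure $\mu_f$ on $\RR\times\ZZ$, with $\mu_{\alpha(D)f}=|\alpha|^2\mu_f$. Suppose that there are $s$ and a compact neighbourhood $S$ of $x$ such that
\begin{equation}\label{eq:moments}
\int\big(1+1_\Xi(\eta)|\eta|^N\big)\,\d\mu_f\le C_N\|f\|_{C^s}^2\qquad\text{for all $N$ and all }f\in\cC_S .
\end{equation}
Then $\Lambda$ is regular at $(x,\xi)$.
\end{lemma}
\begin{proof}
Choose coordinates and a frame near $x$ in which the $\cL_{Y_j}$ are partial derivatives. Take a closed conic neighbourhood $\Theta$ of $(x,\xi)$ on which $|\eta|\ge c|\xi|$ and whose projection lies in the interior of a closed subcone $\Xi'\subset\Xi$. Fix $N$, and take $j>N+s+2$.

Let $\alpha_0(\eta)$ be a symbol of order $0$ which vanishes on $\Xi'$ and equals $1$ for large $\eta\notin\Xi$, and let $\alpha_1(\eta)=\langle\eta\rangle^{-j}$. Convolve both with a non-negative Schwartz function of integral $1$ whose Fourier transform has small support. Then $\alpha_0$ changes by a rapidly decreasing function, provided we let its convolution kernel be cut off by a function equal to $1$ near the origin instead; we make this choice for $\alpha_0$. The new $\alpha_1$ is comparable to $\langle\eta\rangle^{-j}$. Both operators $\alpha_i(D)$ now map $\cC_{S'}$ to $\cC_S$, for a smaller neighbourhood $S'$ of $x$ independent of $N$. We have
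\[
1\le C\Big(|\alpha_0|^2+|\alpha_1|^2\big(1+1_\Xi|\eta|^{2j}\big)\Big).
\]
So \eqref{eq:moments} gives $\Lambda(f,f)\le C(\|\alpha_0(D)f\|_{C^s}^2+\|\alpha_1(D)f\|_{C^s}^2)$ for $f\in\cC_{S'}$. Both multipliers are bounded, and they are $O(|\xi|^{-j})$ near $\Theta$. By the Sobolev embedding, the right side is continuous on $\cE^N_\Theta(S')$.
\end{proof}

\begin{proposition}\label{prop:ext}
$\Lambda_T^+$ is regular at every $(x,\xi)\in\cN^-$ with $x\in\MI$.
\end{proposition}
\begin{proof}
Let $r$ be the radius of $x$, and put $\omega_0=\xi(\partial_t)$ and $m_0=-\xi(\partial_\varphi)$. Carter's vector field is future-directed timelike, so
\begin{equation}\label{eq:carter}
\omega_0-m_0\Omega(r)<0 .
\end{equation}
We treat the two terms of \eqref{eq:exterior} separately. Each is the mass of a measure $\mu_f=n(\nu)\rho\,\d\omega$ with $\nu=\omega-m\Omega_\bullet$. For the horizon term $\Omega_\bullet=\Omega_H$ and $n=n_{T_H}$, and for the other $\Omega_\bullet=0$ and $n=n_T$. In both cases $\nu\rho\ge0$, so \eqref{eq:holder} gives
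\begin{equation}\label{eq:threshold}
|\rho|\le C|\nu|^{1/2}\langle m\rangle^{-4}|h|_Z^2 .
\end{equation}
Also $|n(\nu)|\le C(1+|\nu|^{-1})$. Since $\rho$ does not depend on the potential, Corollary~\ref{cor:bound} allows us to replace $|h|_Z$ by $C\|f\|_{C^s}$ in all bounds. In particular the total mass of $\mu_f$ is at most $C\|f\|^2_{C^s}$.

\emph{Case 1: $\omega_0-m_0\Omega_\bullet<0$.} The function $n(\nu)$ vanishes or decays exponentially as $\nu\to-\infty$. So \eqref{eq:moments} holds with $Y_1=\partial_t+\Omega_\bullet\partial_\varphi$ and $\Xi=(-\infty,0)$.

\emph{Case 2: $\omega_0-m_0\Omega_\bullet\ge0$.} By \eqref{eq:carter} we have $m_0(\Omega(r)-\Omega_\bullet)>0$. So $a>0$, $m_0\ne0$, and $\partial_t,\partial_\varphi$ are independent at $x$. Put $\Omega'=\omega_0/m_0$.

For the term $\rho_I$ we get $m_0>0$ and $0\le\Omega'<\Omega(r)$. Choose $r_1>r$ with $\Omega(r_1)=\Omega'$, or any $r_1>\max(r,2\fm)$ if $\Omega'=0$. For the term $\rho_H$ we get $m_0<0$ and $\Omega(r)<\Omega'\le\Omega_H$. Choose $r_1\in(r_+,r)$ with $\Omega(r_1)=\Omega'$, or $r_1$ close to $r_+$ if $\Omega'=\Omega_H$.

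In each case $\partial_t+\Omega'\partial_\varphi$ is timelike on $\{r=r_1\}$. Moreover, for $f$ supported near $x$, the radius $R=r_1$ is allowed in \eqref{eq:rhoI} or in \eqref{eq:rhoH} respectively. Lemma~\ref{lem:wall} gives $|\rho|\le C_N\langle m\rangle^{-2N}\|f\|_{C^s}^2$ on the cone $\Xi=\{|\omega-m\Omega'|<\epsilon|m|\}$, with $s$ independent of $N$. Taking the geometric mean with \eqref{eq:threshold}, we obtain
\[
n(\nu)\rho\le C_N\big(|\nu|^{1/4}+|\nu|^{-3/4}\big)\langle m\rangle^{-N}\|f\|_{C^s}^2\qquad\text{on }\Xi .
\]
This gives \eqref{eq:moments} with $Y_1=\partial_t$ and $Y_2=-\partial_\varphi$.

In both cases Lemma~\ref{lem:spectral} applies, by \eqref{eq:mult}.
\end{proof}

\subsection{Regularity inside the Black Hole}

\begin{proposition}\label{prop:int}
Let $(x,\xi)\in\cN^-$, and suppose that the corresponding null geodesic in $\M$ does not meet $\MI$. Then $\Lambda_T^+$ is regular at $(x,\xi)$.
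\end{proposition}
\begin{proof}
The geodesic lies in $\{U\ge0,\ V>0\}$. Its extension to $\widehat\M$ must meet the Cauchy surface $\{U+V=0\}$, so in the past it reaches $\cH$. It crosses $\cH$ transversally, because $\cH$ is totally geodesic. Choose a small compact neighbourhood $S$ of $x$, and a small closed conic neighbourhood $\Theta$ of $(x,\xi)$ over $S$. Then all past-directed null geodesics issuing from $\Theta$ cross $\cH$ transversally and reach a compact set $S'\subset\{V<0,\ r>r_0\}$. Up to that moment they stay in a compact set.

We claim that these geodesics avoid $W_{t_0}$ if $t_0$ is sufficiently negative. It suffices to bound $\ft$ from below on $J^-(S')\cap\{U<0,\ r\ge r_0\}$. On this set $V<0$ and $r<r_+$, and causal curves from it to $S'$ stay in $\{V<0,\ r\ge r_0\}$. By the isometry exchanging $U$ and $V$, the function $-\kappa^{-1}\log(-V)+F(r)$ increases along these curves. Hence $|V|$ is bounded from below on the set. Since $UV$ is bounded there, $|U|$ is bounded from above, which proves the claim.

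Fix such a $t_0$, and take $R>r_+$ so large that $S$ and the parts of the geodesics in $\overline\M$ lie in $\{r<R\}$. Let $f\in\cE^N_\Theta(S)$, not necessarily conserved. The wavefront set of $\G_1^-f$ lies in the union of $\Theta$ and the past-directed bicharacteristics issuing from it. So $\G_1^-f$ is smooth on $W_{t_0}$ and near $\M\cap\{r=R\}$, and its restrictions there depend continuously on $f$. By \eqref{eq:open}, there is a continuous seminorm $p$ on $\cE^N_\Theta(S)$ with
\[
\inf_h|h|_Z\le p(f)\quad\text{for }f\in\cC_S,\qquad Z=(\M\cap\{r=R\})\cup(\cH\cap W_{t_0-2}).
\]
By \eqref{eq:holder} we get $\Lambda_I^+(f,f)\le Cp(f)^2$. Next let $\chi(U)$ vanish for very negative $U$, with $1-\chi$ supported in $\cH\cap W_{t_0-2}$. By Proposition~\ref{prop:horizon}(iii) and \eqref{eq:thermal}, the contribution of $(1-\chi)\beta_f$ to the seminorm $\Lambda_H^+(f,f)^{1/2}$ is at most $Cp(f)$.

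It remains to treat $\chi\beta_f$. By Proposition~\ref{prop:horizon}, $\beta_f$ is the solution of $\partial_U^2\beta=\cA\G_1^-f$ which vanishes for large $U$. This definition extends continuously to all $f\in\cE^N_\Theta(S)$. Indeed, by transversality, every covector in the wavefront set of $\G_1^-f$ over $\cH$ is strictly negative on $\partial_U$. So the restriction to $\cH$ exists, and its wavefront set lies in $\{k<0\}$, where $k$ is dual to $U$. The same holds for $\beta_f$: on $\{k>0\}$ by ellipticity, and on $\{k=0\}$ by propagating regularity along $\partial_U$ from large $U$. Therefore the full Fourier transform of $\chi\beta_f$, localized on the sphere, decreases rapidly on $\{k\ge0\}$. The map
\[
f\longmapsto 1_{k>0}\,k^{1/2}\,\widehat{\chi\beta_f}\in L^2(\RR\times\Sph^2)
\]
is thus defined on all of $\cE^N_\Theta(S)$, and it is continuous by the closed graph theorem.
\end{proof}

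\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:state}, the forms $\Lambda_T^\pm$ define an invariant quasifree state and are continuous on each $\cC_S$. A bicharacteristic in $\cN^-$ either passes over $\MI$ or does not. In the first case Proposition~\ref{prop:ext}, and in the second Proposition~\ref{prop:int}, provides a point on it at which $\Lambda_T^+$ is regular. Complex conjugation exchanges $\Lambda_T^+$ with $\Lambda_T^-$ and $\cN^-$ with $\cN^+$, so the corresponding statement holds for $\Lambda_T^-$. By Theorem~\ref{thm:criterion} the state is Hadamard on $\M$. For $T=0$ this is assertion (i).

If $a=0$ and $T=T_H$, then $\Omega_H=0$. By \eqref{eq:exterior}, the spectral densities of $\Lambda^\pm_T$ on $\MI$ are $\pm n_{T_H}(\pm\omega)(\rho_H+\rho_I)$. The identity $-n_{T_H}(-\omega)=e^{-\omega/T_H}n_{T_H}(\omega)$ is then the KMS condition for time translations, which proves (ii).
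\end{proof}

\begin{remark}
Theorem~\ref{thm:main} concerns the region $\M$. We do not treat the extension of the Hartle--Hawking state to the rest of the Kruskal spacetime, or the convergence of other states to the Unruh state at late times.
\end{remark}

\begin{thebibliography}{99}\setlength{\itemsep}{0pt}
\bibitem{AD} L.~F. Abbott and S.~Deser. Stability of gravity with a cosmological constant. \emph{Nucl. Phys. B} 195 (1982).
\bibitem{BDM} M.~Benini, C.~Dappiaggi and S.~Murro. Radiative observables for linearized gravity on asymptotically flat spacetimes and their boundary induced states. \emph{J. Math. Phys.} 55 (2014).
\bibitem{BD} D.~R. Brill and S.~Deser. Variational methods and positive energy in general relativity. \emph{Ann. Phys.} 50 (1968).
\bibitem{CCH} P.~Candelas, P.~Chrzanowski and K.~W. Howard. Quantization of electromagnetic and gravitational perturbations of a Kerr black hole. \emph{Phys. Rev. D} 24 (1981).
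\bibitem{CM} M.~Costabel and A.~McIntosh. On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains. \emph{Math. Z.} 265 (2010).
\bibitem{DRS} M.~Dafermos, I.~Rodnianski and Y.~Shlapentokh-Rothman. Decay for solutions of the wave equation on Kerr exterior spacetimes III. \emph{Ann. of Math.} 183 (2016).
\bibitem{DMP} C.~Dappiaggi, V.~Moretti and N.~Pinamonti. Rigorous construction and Hadamard property of the Unruh state in Schwarzschild spacetime. \emph{Adv. Theor. Math. Phys.} 15 (2011).
\bibitem{DH} T.~Dray and G.~'t~Hooft. The gravitational shock wave of a massless particle. \emph{Nucl. Phys. B} 253 (1985).
\bibitem{FH} C.~J. Fewster and D.~S. Hunt. Quantization of linearized gravity in cosmological vacuum spacetimes. \emph{Rev. Math. Phys.} 25 (2013).
\bibitem{Ge2} C.~G\'erard. The Hartle--Hawking--Israel state on spacetimes with stationary bifurcate Killing horizons. \emph{Rev. Math. Phys.} 33 (2021).
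\bibitem{Ge1} C.~G\'erard. Hadamard states for linearized gravity on spacetimes with compact Cauchy surfaces. arXiv:2311.11043.
\bibitem{GHW} C.~G\'erard, D.~H\"afner and M.~Wrochna. The Unruh state for massless fermions on Kerr spacetime and its Hadamard property. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).
\bibitem{GMW} C.~G\'erard, M.~Molodyk and M.~Wrochna. Hadamard states for linearized gravity on asymptotically flat spacetimes. arXiv:2610.31214.
\bibitem{GW} C.~G\'erard and M.~Wrochna. Hadamard states for the linearized Yang--Mills equation on curved spacetime. \emph{Commun. Math. Phys.} 337 (2015).
\bibitem{HS} T.-P. Hack and A.~Schenkel. Linear bosonic and fermionic quantum gauge theories on curved spacetimes. \emph{Gen. Relativ. Gravit.} 45 (2013).
\bibitem{HHV} D.~H\"afner, P.~Hintz and A.~Vasy. Linear stability of Kerr black holes in the full subextremal range. arXiv:2506.21183.
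\bibitem{HK1} D.~H\"afner and C.~Klein. Hadamard property of the Unruh state for massless fermions on Kerr spacetime: the large $a$ case. Preprint (2024).
\bibitem{HK2} D.~H\"afner and C.~Klein. The Unruh state for bosonic Teukolsky fields on subextreme Kerr spacetimes. arXiv:2602.09796.
\bibitem{Ha} S.~W. Hawking. Particle creation by black holes. \emph{Commun. Math. Phys.} 43 (1975).
\bibitem{HW} S.~Hollands and R.~M. Wald. Stability of black holes and black branes. \emph{Commun. Math. Phys.} 321 (2013).
\bibitem{Ho} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I, III, IV}. Springer, 1983--1985.
\bibitem{IMOT} P.~Isett, Y.~Mao, S.-J. Oh and Z.~Tao. Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I. arXiv:2509.04617.
\bibitem{IZ} C.~Iuliano and J.~Zahn. Canonical quantization of Teukolsky fields on Kerr background. arXiv:2307.07467.
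\bibitem{KW} B.~S. Kay and R.~M. Wald. Theorems on the uniqueness and thermal properties of stationary, nonsingular, quasifree states on spacetimes with a bifurcate Killing horizon. \emph{Phys. Rep.} 207 (1991).
\bibitem{Kl} C.~Klein. Construction of the Unruh state for a real scalar field on the Kerr--de Sitter spacetime. arXiv:2206.05073.
\bibitem{Mi} P.~Millet. Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$. arXiv:2302.06946.
\bibitem{MS} S.~Murro and G.~Schmid. The quantization of Maxwell theory in the Cauchy radiation gauge: Hodge decomposition and Hadamard states. arXiv:2401.08403.
\bibitem{No} K.~Nomizu. On local and global existence of Killing vector fields. \emph{Ann. of Math.} 72 (1960).
\bibitem{ON} B.~O'Neill. \emph{The Geometry of Kerr Black Holes}. A K Peters, 1995.
\bibitem{Pa} D.~N. Page. Particle emission rates from a black hole II. \emph{Phys. Rev. D} 14 (1976).
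\bibitem{SV} H.~Sahlmann and R.~Verch. Passivity and microlocal spectrum condition. \emph{Commun. Math. Phys.} 214 (2000).
\bibitem{Sa} K.~Sanders. On the construction of Hartle--Hawking--Israel states across a static bifurcate Killing horizon. \emph{Lett. Math. Phys.} 105 (2015).
\bibitem{SVW} A.~Strohmaier, R.~Verch and M.~Wollenberg. Microlocal analysis of quantum fields on curved spacetimes: analytic wavefront sets and Reeh--Schlieder theorems. \emph{J. Math. Phys.} 43 (2002).
\bibitem{Un} W.~G. Unruh. Notes on black-hole evaporation. \emph{Phys. Rev. D} 14 (1976).
\end{thebibliography}
\end{document}
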